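# Clause Learning without Restarts: A Quasi-Polynomial Simulation of Resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that depth-first clause learning without restarts, as formalized by the proof system regWRTI, simulates resolution with quasi-polynomial overhead. Every CNF with a resolution refutation of length $S$ has a regWRTI refutation, and hence a pool resolution refutation, of size $2^{O(\log^{28}S)}$. No variables or clauses are added, and the clause width is unrestricted. In particular, these systems cannot be separated exponentially from resolution. As in the calculus NRCL of Alagi and Weidenbach, we measure progress by learning non-redundant clauses. We use branches that are already contradictory in place of restarts, and a weight argument produces enough of them from the variables of the formula itself.

## 1 Introduction

Conflict-driven clause learning with restarts polynomially simulates resolution [3, 18]. Clause learning without restarts is usually studied through two proof systems: *pool resolution* [17, 19] and *regWRTI* [8]. The latter characterizes depth-first search with learning by unit propagation, where the search may continue to branch after a conflict.

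The strength of these systems relative to resolution is a long-standing question [7, 8, 9]. The known general simulations first add variables and clauses to the input [5, 8, 17]. For unchanged inputs, short refutations are known for particular families [7, 9]. Regular resolution is exponentially weaker than resolution [2], and highly irregular formulas have been proposed as candidates for separating pool resolution as well [11].

In this paper, we rule out an exponential separation. We transform any resolution refutation of length $S$ into a regWRTI refutation of the same formula of size $2^{O(\log^{28}S)}$. To our knowledge, no subexponential simulation was known for arbitrary formulas. Our bound does not decide whether a polynomial simulation exists.

NRCL [1] learns only non-redundant clauses and terminates because there are finitely many of them. We use a similar, quantitative argument: a search that opens branches only to learn a non-redundant clause from a small set stays small. This lets us eliminate any $O(\log\log S)$ variables from the reasoning.

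Eliminated variables give a substitute for restarts. Once the trail falsifies a clause, we can stay in that branch and learn other clauses, since every sub-branch can be closed at will. We call such a branch a *slot*. A long derivation needs a long sequence of slots, and it must avoid the variables that distinguish them. The eliminated variables supply only polylogarithmically many slots. We spend these on making $O(\log S)$ further variables forced, and the forced variables supply enough slots for the whole refutation.

Section 2 fixes the notation, Section 3 gives a small search calculus, and Section 4 translates its runs into regWRTI. Section 5 contains the non-redundancy argument. Section 6 develops slots, Section 7 finds the forced variables, and Section 8 assembles the simulation. Sections 9 and 10 discuss related work and the limits of the result.

## 2 Preliminaries

### 2.1 Basic Definitions

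A *clause* is a set of literals without a complementary pair. *Assignments* are partial, and we identify them with consistent sets of literals. We write $\sigma\tau$ for $\sigma\cup\tau$, and $\neg C$ for the least assignment falsifying $C$.

An assignment *avoids* a set $X$ of variables if it assigns none of them. An *extension of $\sigma$ to $X$* assigns, in addition, exactly the unassigned variables of $X$. The restriction $F|_\sigma$ deletes satisfied clauses and false literals. Logarithms are binary.

Throughout, $\pi$ is a resolution refutation of $F$ with $S$ lines, and $\ell=\lceil\log S\rceil$. We discard unused lines and input clauses. Then $F$ has at most $S$ clauses. It also has at most $S$ variables, because each variable is resolved on.

**Proposition 2.1.** For every assignment $\sigma$:

1. $F|_\sigma$ has a refutation with at most $S$ lines, each contained in $C|_\sigma$ for some line $C$ of $\pi$ that $\sigma$ does not satisfy.
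2. $F|_\sigma$ has a clause with at most $\ell$ literals.

**Proof:** The first claim is the usual restriction of a refutation. If the second failed, a random assignment would falsify $F|_\sigma$ with probability at most $S2^{-\ell-1}<1$. **Qed.**

### 2.2 Resolution Trees with Lemmas

The *w-resolution* rule on $v$ infers $(C_0\setminus\{v\})\cup(C_1\setminus\{\neg v\})$ from $C_0$ and $C_1$. The premises need not contain $v$.

**Definition 2.2 ([8]).** A *regWRTL refutation* of $F$ is an ordered binary tree of w-resolution inferences that derives the empty clause and uses no variable twice as a pivot on a path. Each leaf is a clause of $F$ or a *lemma*, that is, the label of an earlier node in post-order. Its size is its number of nodes.

It is a *regWRTI refutation* if every lemma labels an earlier node whose subtree consists of ordinary resolution inferences, each with a leaf among its premises.

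We use *pool resolution* in its original sense, which allows degenerate inferences [17, 19]. Every regWRTL refutation yields a pool refutation of no greater size [9].

### 2.3 Parameters

The following values are used from Section 5 on.

| Parameter | Order | Role |
|---|---|---|
| $t=2\ell$ | $\ell$ | digits of a counter |
| $g=2^{\lceil 2\log\ell\rceil}$ | $\ell^2$ | number of components |
| $\varepsilon=1/(160tg)$ | $\ell^{-3}$ | decay rate of clause weights |
| $k=2\ell/\varepsilon$ | $\ell^4$ | width threshold |
| $\delta=1/(8gtk)$ | $\ell^{-7}$ | frequency threshold |
| $m=t(gk+1)$ | $\ell^7$ | variables of a counter |
| $h=4g/\delta+1$ | $\ell^9$ | depth of an epoch |
| $u=g(th+m)$ | $\ell^{12}$ | variables assigned in all epochs |
| $q=\lceil\log(hm(m+1))\rceil$ | $\log\ell$ | variables eliminated for one epoch |
| $Q=q+\log g$ | $\log\ell$ | all eliminated variables |
| $c=2^Q$ | $\ell^{25}$ | their assignments |
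| $K=2m+Q+c\ell$ | $\ell^{26}$ | logarithm of the size of a batch |
| $n_0=8(K+u+2\ell)$ | $\ell^{26}$ | threshold for exhaustive search |

For bounded $S$, a complete decision tree has bounded size. We may therefore assume that $\ell$ is large. In particular,
$$Q\le\ell,\qquad 2cS\le 2^t,\qquad 8q\le 2^q,\qquad (4\ell+5)\log g\le g/2. \tag{1}$$

## 3 Calculus

### 3.1 Rules

A *state* $(\Gamma;D)$ consists of a trail and a clause database. The *trail* $\Gamma$ is a sequence of literals over distinct variables, some of them marked as flipped. The initial state is $(\emptyset;F)$.

To obtain $\operatorname{back}(\Gamma)$, delete the flipped literals at the end of $\Gamma$. If nothing remains, the result is $\bot$. Otherwise, negate the last literal and mark it as flipped.

**Decide**
$$(\Gamma;D)\Rightarrow(\Gamma,L;\,D)$$
if $L$ is unassigned in $\Gamma$.

**Close**
$$(\Gamma;D)\Rightarrow(\operatorname{back}(\Gamma);\,D)$$
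if $\Gamma$ falsifies a clause of $D$.

**Learn**
$$(\Gamma;D)\Rightarrow(\operatorname{back}(\Gamma);\,D\cup\{A\lor A'\})$$
if $A\lor v$ and $A'\lor\neg v$ are in $D$, the variable $v$ is unassigned, and $\Gamma$ falsifies $A\lor A'$.

A run is *complete* when its trail becomes $\bot$. It traverses a binary tree depth-first: *Decide* splits a node, and the other two rules make it a leaf. We identify nodes with their trails. There is no restart rule, and *Decide* remains applicable after a conflict.

**Definition 3.1.** An assignment is *refuted* if it falsifies a clause of the current database. A *task* is a pair $(\tau,v)$ where $\tau$ leaves the variable $v$ unassigned. The task is

- *enabled* if both extensions of $\tau$ to $\{v\}$ are refuted, but $\tau$ is not;
- *available* at $\Gamma$ if $\Gamma\tau$ is consistent and leaves $v$ unassigned.

A refuted assignment stays refuted, and so do all its extensions.

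**Lemma 3.2.** An enabled and available task $(\tau,v)$ can be executed by at most $S$ applications of *Decide* and one of *Learn*. Afterwards $\tau$ is refuted. The learned clause is not subsumed by any earlier clause.

**Proof:** Since $\tau$ is not refuted, its two extensions falsify database clauses $A\lor v$ and $A'\lor\neg v$, where $\tau$ falsifies $A\lor A'$. Decide the missing literals of $\tau$ and learn $A\lor A'$. An earlier clause subsuming it would have been falsified by $\tau$. **Qed.**

### 3.2 Example

Let $F=\{x,\ y\lor v,\ y\lor\neg v,\ \neg x\lor\neg y\}$. We decide $\neg x$, ignore the conflict, decide $\neg y$, and learn the clause $y$. Closing the branch $\neg x,y$ leads to the trail $x$. We decide $\neg y$ again and close both remaining branches, the first with the learned clause.

Thus a clause learned in a contradictory branch is useful outside it, provided it avoids the variables of that branch.

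## 4 Soundness

**Theorem 4.1.** A complete run with $s$ steps yields a regWRTI refutation of $F$ with at most $3s$ nodes.

**Proof:** Take the tree of the run. Label each *Close* leaf with a falsified database clause. Label each *Learn* leaf with the learned clause, and attach its two premises as children. Label the remaining nodes by w-resolution on their decision variables.

By induction, every label is falsified by the trail of its node, so the root has the empty clause. No pivot repeats on a path. Every leaf clause outside $F$ was added by an earlier application of *Learn*. It therefore labels an earlier node obtained by one ordinary resolution inference from two leaves. **Qed.**

## 5 Redundancy

We begin the run with two preparatory phases. Each passes some nodes on to the next phase, which completes their subtrees as they are reached.

### 5.1 Learning Non-Redundant Clauses

**Definition 5.1.** A node $\rho$ is *saturated* if the following holds when it is reached. Whenever $\tau\supseteq\rho$, $|B|\le Q$, and every extension of $\tau$ to $B$ falsifies a clause of $F$, the assignment $\tau$ is refuted.

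This property persists at all nodes below $\rho$.

**Theorem 5.2.** There is a strategy that passes on at most $S^{c+1}+1$ nodes, all saturated, and takes at most $(S+1)S^c$ steps outside their subtrees.

**Proof:** Let $\mathcal L_0=F$, and let $\mathcal L_{i+1}$ consist of $\mathcal L_i$ and all resolvents of its clauses. Two clauses have at most one non-tautological resolvent. Hence $|\mathcal L_{i+1}|\le|\mathcal L_i|^2$ and $|\mathcal L_Q|\le S^c$.

Declare the root open. At an open node $\rho$, look for an enabled and available task $(\neg C,v)$ with $C\in\mathcal L_Q$. If there is one, execute it and declare the second children of its decisions open. Otherwise pass $\rho$ on. Each execution makes a further clause of $\mathcal L_Q$ subsumed, so there are at most $S^c$ executions. This gives both bounds.

Suppose $\rho$ is passed on, and let $\tau,B$ be as in Definition 5.1. We may assume that $\tau$ avoids $B$. We show by induction on $|B|$ that $\tau$ falsifies some $C\in\mathcal L_{|B|}$ for which $\neg C$ is refuted. The case $B=\emptyset$ is immediate.

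Otherwise take $v\in B$, and let $C_0,C_1$ be such clauses for the two extensions of $\tau$ to $\{v\}$. If one of them does not mention $v$, it serves for $\tau$. If both do, their resolvent $C\in\mathcal L_{|B|}$ is falsified by $\tau$. The task $(\neg C,v)$ is then available at $\rho$, and both extensions of $\neg C$ to $\{v\}$ are refuted. The task is not enabled, so $\neg C$ is refuted. **Qed.**

### 5.2 Removing Wide Lines

**Definition 5.3.** A node with $n$ unassigned variables is *narrow* if every line of $\pi$ that it does not satisfy has at most $n/(8c)$ unassigned literals.

**Lemma 5.4.** Below any node there is a decision tree with $2^{O(c\ell^3)}$ leaves, each of which is narrow or has at most $n_0$ unassigned variables.

**Proof:** We use the fat clause argument of [6, 14] in stages. Suppose a stage starts with $n'>n_0$ unassigned variables. Call an unsatisfied line *fat* if it has more than $n'/(16c)$ unassigned literals.

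While fat lines remain, some unassigned literal occurs in at least a $1/(32c)$ fraction of them. Split on it. The number of fat lines never grows, and the branch satisfying the literal removes this fraction. A path thus takes at most $32c\ell$ such branches, and its length is at most $S$. So the stage has at most $(S+1)^{32c\ell}$ leaves.

A leaf with at least $n'/2$ unassigned variables is narrow. At any other leaf with more than $n_0$ unassigned variables, start a new stage. Each path meets at most $\ell+1$ stages. **Qed.**

## 6 Slots

In Sections 6 and 7, we fix a narrow node $\theta$ at or below a saturated node. Let $V$ be its set of unassigned variables, and assume $n=|V|>n_0$. Partition $V$ into $V_0,V_1$, each of size at least $\lfloor n/2\rfloor$.

### 6.1 Learning in Parallel

**Definition 6.1.** A *slot* is a node at or below $\theta$ whose trail is refuted.

Every node below a slot can be closed. When we describe a tree below a slot, all branches that we do not mention are closed at once.

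**Lemma 6.2 (Batch).** Let $b\in\{0,1\}$, and let at most $2^K$ tasks $(\tau,v)$ be available at a slot $\Gamma$. Suppose that each has $v\in V_b$, and that each $\Gamma\tau$ assigns at most $n/4$ variables of $V$.

Then the subtree of $\Gamma$ can be completed in $O(S2^K)$ steps so that every task enabled at the start has its assignment refuted at the end.

**Proof:** Let $U$ be the set of variables of $V_{1-b}$ that $\Gamma$ leaves unassigned. Each task leaves at least $\lfloor n/2\rfloor-n/4\ge K$ of them unassigned. We can therefore choose, greedily, pairwise distinct total assignments of $U$ consistent with the respective tasks.

Split on $U$ in a fixed order, following only the chosen assignments. Every task gets a node of its own. It is available there, because its pivot is outside $U$. Execute it if it is enabled, and close the node otherwise. **Qed.**

### 6.2 Plans

**Definition 6.3.** A triple $(\sigma,B,X)$ is *admissible* if

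- $B,X\subseteq V$ are disjoint, $|B|=Q$, and $|X|\le m$;
- $\sigma\supseteq\theta$ avoids $B\cup X$;
- the extensions of $\sigma$ to $X$ assign at most $\ell+u$ variables of $V$.

A *$(\sigma,B)$-slot* is a slot whose trail is an extension of $\sigma$ to $B$. A *plan* of length $r$ for $(\sigma,B)$ is a sequence of $r$ procedures, each able to complete the subtree of any such slot. To *run* the plan is to execute its procedures in order at $r$ such slots. Arbitrary steps may occur in between.

All tasks below extend $\sigma$, avoid $B$, and assign at most $n/8$ variables outside $\operatorname{dom}\sigma\cup X$. Together with the trail, they assign at most $2\ell+u+n/8\le n/4$ variables of $V$. Thus they meet the width condition of Lemma 6.2.

**Lemma 6.4 (Merging).** Let $(\sigma,B,X)$ be admissible. Let $\mathcal A$ be a set of at most $2^{K-m}$ assignments that extend $\sigma$, avoid $B$, and assign at most $n/8$ variables outside $\operatorname{dom}\sigma\cup X$.

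There is a plan of length $|X|$ that refutes every $\tau\in\mathcal A$ whose extensions to $X$ are all refuted at the start.

**Proof:** Write $X=\{x_1,\dots,x_r\}$ and use one slot for each $i=r,\dots,1$. Its batch contains the tasks $(\tau',x_i)$, where $\tau'$ is an extension to $\{x_1,\dots,x_{i-1}\}$ of some $\tau\in\mathcal A$ that leaves $x_i$ unassigned. There are at most $2^K$ tasks, and they share their pivot.

By downward induction on $i$, after this batch all extensions to $\{x_1,\dots,x_{i-1}\}$ of each $\tau$ in question are refuted. **Qed.**

### 6.3 Avoiding a Set of Variables

We next rewrite $\pi$ so that it avoids $B$. The result is long, but it has few levels.

**Lemma 6.5 (Product).** Let $\tau\supseteq\theta$ avoid $B\subseteq V$, where $|B|=Q$. There is a set $\mathcal P$ of at most $cS^c$ assignments, each on at most $n/8$ variables outside $\operatorname{dom}\tau\cup B$, with levels in $\{1,\dots,cS\}$. It contains $\emptyset$, and every $P\in\mathcal P$ has one of the following types:

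1. Every extension of $\tau P$ to $B$ falsifies a clause of $F$.
2. $P$ contains a member of lower level.
3. For some variable $v(P)$ outside $\operatorname{dom}(\tau P)\cup B$, both extensions of $P$ to $\{v(P)\}$ contain members of lower level.

**Proof:** Enumerate the total assignments of $B$ as $y_1,\dots,y_c$. Let $\pi_i$ be the refutation of $F|_{\tau y_i}$ given by Proposition 2.1. Its lines have at most $n/(8c)$ literals.

Take an index $i$, a line $C$ at position $p$ of $\pi_i$, and an initial clause $A_j$ of $\pi_j$ for each $j<i$. If $A_1\lor\dots\lor A_{i-1}\lor C$ is not tautological, put its negation $P$ into $\mathcal P$ with level $(c-i)S+p$. If $P$ arises several times, keep a representation of least level. The bounds on number and width follow, and the last line of $\pi_1$ gives $\emptyset$.

Suppose $C$ is initial. For $i=c$, the member $P$ has type 1. For $i<c$, the same $P$ arises from the empty clause of $\pi_{i+1}$ at a lower level, so this representation is not kept.

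Suppose $C$ is a resolvent on $v$. Replacing $C$ by its premises shows that $P$ has type 3 if it leaves $v$ unassigned. If $P$ assigns $v$, it falsifies one of the premises and has type 2. **Qed.**

### 6.4 Counters

The next theorem turns few slots into many. We exclude the assignments of $X$ in order of weight. Once the smaller ones are excluded, the true variables of the next one are forced by its false variables, and can serve as a counter.

**Theorem 6.6 (Counter).** Let $(\sigma,B,X)$ be admissible. Let $X$ be the variable set of $t$ non-empty, pairwise variable-disjoint clauses, called *blocks*. They need not belong to $F$.

There is a plan of length at most $m(m+1)$ that refutes $\sigma$, provided that at its start $\sigma\alpha$ is refuted for every $\alpha\in\{0,1\}^X$ falsifying a block.

**Proof:** Rename polarities so that the blocks are positive. Call $\alpha$ *live* if it satisfies every block. Its *weight* is its number of ones, and $\alpha^0$ is its restriction to its zeros. For live $\alpha$, let $\mathcal P_\alpha$ be given by Lemma 6.5 for $\tau=\sigma\alpha$.

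The plan has rounds $d=1,\dots,|X|$. Round $d$ refutes $\sigma\alpha^0$ for all live $\alpha$ of weight $d$. This suffices, since the all-one assignment is live and has no zeros. By induction and the hypothesis, $\sigma\beta$ is refuted before round $d$ for every $\beta$ of weight less than $d$.

*First part.* Let $\mathcal A$ consist of all $\sigma\alpha^0P$, where $\alpha$ is live of weight $d$ and $P\in\mathcal P_\alpha$ has type 1. Then $|\mathcal A|\le2^mcS^c\le2^{K-m}$.

An extension of $\sigma\alpha^0P$ to $X$ has the form $\sigma\beta P$ with $\beta\le\alpha$ coordinatewise. If $\beta\ne\alpha$, it is refuted because $\beta$ has smaller weight. If $\beta=\alpha$, it is refuted by saturation. So Lemma 6.4 refutes all of $\mathcal A$ in $|X|$ slots.

*Second part.* In one further slot, build the complete decision tree on $X$, block by block and with value $0$ first. For a leaf $\beta$, let $j(\beta)$ be the $t$-digit binary number whose $i$th most significant digit says whether $\beta$ satisfies block $i$.

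Write $j(\beta)=2(p-1)+b$ with $b\in\{0,1\}$. At $\beta$, execute the batch of all tasks $(\sigma\alpha^0P,\,v(P))$ such that

- $\alpha\ge\beta$ is live of weight $d$;
- $P\in\mathcal P_\alpha$ has type 3 and level $p$;
- $v(P)\in V_b$.

These tasks are available, since $\beta\supseteq\alpha^0$ and both $P$ and $v(P)$ lie outside $\operatorname{dom}\sigma\cup B\cup X$. There are at most $2^K$ of them.

Fix a live $\alpha$ of weight $d$. For $0\le j<2^t$, obtain $\beta_j$ from $\alpha$ by zeroing the blocks at the zero digits of $j$. Then $\beta_j\le\alpha$ and $j(\beta_j)=j$. Moreover, the leaves $\beta_0,\beta_1,\dots$ are visited in this order.

Since $2cS\le2^t$, the tasks of $\alpha$ are therefore executed level by level. By induction on the level, $\sigma\alpha^0P$ becomes refuted for every $P\in\mathcal P_\alpha$. Type 1 was handled in the first part, type 2 follows by containment, and type 3 follows from its task. Taking $P=\emptyset$ finishes the round. **Qed.**

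## 7 Epochs

Theorem 6.6 needs blocks that avoid $B$. In an arbitrary formula, a fixed $B$ may meet all narrow clauses after a few decisions. We therefore write $B=Z\cup Y$.

The set $Z$ is fixed and supplies $g/2$ slots. In each of them we choose $Y$ afresh, so that the currently relevant clauses mostly avoid it. The work done with one choice of $Y$ is an *epoch*. The essential point is that an epoch makes progress on half of the remaining assignments of $Z$ at once.

### 7.1 Weights

Fix $Z\subseteq V$ with $|Z|=\log g$. We call the $g$ total assignments of $Z$ *components*.

**Definition 7.1.** A *position* $(\sigma,I)$ consists of an assignment $\sigma\supseteq\theta$ avoiding $Z$ and a set $I$ of components, such that $\sigma z$ falsifies a clause of $F$ for every component $z\notin I$. We set
$$W_z(\sigma)=\sum_{\substack{C\in F\\ C\text{ not satisfied by }\sigma z}} e^{-\varepsilon\,\left|C|_{\sigma z}\right|},\qquad
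\Phi(\sigma,I)=\frac1{|I|}\sum_{z\in I}\log W_z(\sigma),$$
the latter for $I\ne\emptyset$.

By Proposition 2.1, $1/2\le W_z(\sigma)\le S$, so $-1\le\Phi\le\ell$. If $I=\emptyset$, then $\sigma$ is refuted by saturation.

For the rest of this section, fix a position $(\sigma_0,I)$ with $I\neq\emptyset$. Assume that $\sigma_0$ assigns at most $\ell+u-(th+m)$ variables of $V$.

An *item* is a pair $(z,C)\in I\times F$. Let $\sigma\supseteq\sigma_0$ avoid $Z$. At $\sigma$, the item has weight $0$ if $\sigma z$ satisfies $C$. Otherwise it has the clause $C|_{\sigma z}$ and the weight
$$e^{-\varepsilon\left|C|_{\sigma z}\right|}\big/W_z(\sigma_0).$$
Let $\omega(\sigma)$ be the total weight, so $\omega(\sigma_0)=|I|\le g$. The *frequency* $f_\sigma(x)$ is the total weight of the items whose clause contains the variable $x$.

The *gain* of a step from $\sigma$ to an extension is the sum of all increases of item weights. Assigning $j\le t$ variables of an item multiplies its weight by at most $e^{\varepsilon j}\le1+2\varepsilon j$. Hence assigning a set $X$ of at most $t$ variables has gain at most
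$$2\varepsilon\sum_{x\in X}f_\sigma(x). \tag{2}$$

Since $\theta$ is narrow, $\sum_xf_{\sigma_0}(x)\le gn/(8c)=n/2^{q+3}$. By (1), at most $n/4$ variables have frequency above $1/(16q)$. We can thus choose a set $Y$ of $q$ unassigned variables outside $Z$ with
$$\sum_{y\in Y}f_{\sigma_0}(y)\le1/16. \tag{3}$$

### 7.2 Points of an Epoch

We define a tree of assignments, called *points*, with root $\sigma_0$. A variable is *frequent* at $\sigma$ if it lies outside $Y$ and has frequency above $\delta$.

**Chain point.** Suppose $\sigma$ has at least $t$ frequent variables. Choose $t$ of them, sorted so that
$$f_\sigma(x_1)\le\dots\le f_\sigma(x_t).$$
Let $L_i$ be a literal of $x_i$ that occurs in items of total weight at least $f_\sigma(x_i)/2$. The children of $\sigma$ are
$$\sigma_i=\sigma\cup\{\neg L_1,\dots,\neg L_{i-1},L_i\},\qquad 1\le i\le t.$$
The construction continues at each child.

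**Split point.** Suppose $\sigma$ has fewer than $t$ frequent variables. Its children are its extensions to these variables. They are *end points*, and the construction stops there.

In both cases the children are leaves of a decision tree below $\sigma$ of depth at most $t$.

**Lemma 7.2.** Every end point $\tau$ has depth less than $h$ in the tree of points. The total gain on its path from $\sigma_0$ is at most $1/16$. Moreover, $f_\tau(x)\le2\delta$ for all $x\notin Y$.

**Proof:** Consider a step from a chain point $\sigma$ to $\sigma_i$. The items containing $L_i$ lose their weight. By (2) and the sorting, the gain is at most $2\varepsilon t f_\sigma(x_i)$. Since $\varepsilon t\le1/8$,
$$\omega(\sigma)-\omega(\sigma_i)\ \ge\ \left(\tfrac12-2\varepsilon t\right)f_\sigma(x_i)\ \ge\ \tfrac14f_\sigma(x_i)\ >\ \delta/4 .$$
So a path has fewer than $4g/\delta$ such steps, which proves the depth bound.

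The same inequality bounds the gain of each such step by $8\varepsilon t$ times the decrease of $\omega$. Their total gain is therefore at most $8\varepsilon tg$. The final step has gain at most $2\varepsilon tg$, because no frequency exceeds $\omega\le g$. The sum is $10\varepsilon tg=1/16$.

The final step assigns all frequent variables and multiplies weights by at most $e^{\varepsilon t}\le2$. This gives the last claim. **Qed.**

### 7.3 Exits

For an end point $\tau$, let
$$J=\{z\in I: W_z(\tau)>W_z(\sigma_0)/2\}.$$

**Lemma 7.3.** If $|J|\le|I|/2$, then $\Phi(\tau,I)\le\Phi(\sigma_0,I)-1/4$.

If $|J|>|I|/2$, there are $t$ non-empty, pairwise variable-disjoint blocks on a set $X$ of at most $m$ unassigned variables outside $Z\cup Y$, such that $(\tau\alpha,I\setminus J)$ is a position whenever $\alpha\in\{0,1\}^X$ falsifies a block.

**Proof:** Put $r_z=W_z(\tau)/W_z(\sigma_0)$. By Lemma 7.2, $\sum_{z\in I}\max(r_z-1,0)\le1/16$. In the first case,
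$$\sum_{z\in I}\log r_z\le-\frac{|I|}2+\frac1{16\ln2}\le-\frac{|I|}4 .$$

For the second case, fix $z\in J$. At $\tau$, its items have total weight above $1/2$. Those meeting $Y$ weigh at most $1/8$, by (3) and the bound on the gain. Those with more than $k$ literals weigh at most $2Se^{-\varepsilon k}=2Se^{-2\ell}\le1/8$. The remaining items, which we call *good*, weigh more than $1/4$.

We greedily choose a good clause $C_{z,i}$ for every $z\in J$ and $i\le t$, all pairwise variable-disjoint. This is possible because earlier choices use at most $gtk$ variables. The items meeting these variables weigh at most $2\delta gtk=1/4$. Empty clauses may be chosen repeatedly.

Let block $i$ be $\bigvee_{z\in J}C_{z,i}$, enlarged by one further unused variable outside $Z\cup Y$ to make it non-empty. The blocks use at most $t(gk+1)=m$ variables. If $\alpha$ falsifies a block, then $\tau\alpha z$ falsifies a clause of $F$ for every $z\in J$. **Qed.**

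In the first case, we call $(\tau,I)$ an *exit* of the epoch. In the second case, the exits are the positions $(\tau\alpha,I\setminus J)$ of the lemma. The assignments of all exits are leaves of one decision tree below $\sigma_0$, of depth at most $th+m$.

**Theorem 7.4 (Epoch).** There is a plan for $(\sigma_0,Z\cup Y)$ of length at most $2^q$ that refutes $\sigma_0$, provided that the assignments of all exits are refuted at its start.

**Proof:** Put $B=Z\cup Y$. Each point $\sigma$ has a plan for $(\sigma,B)$ of length at most $m(m+1)$ that refutes it once its children, or its exits, are refuted:

- At a chain point, apply Theorem 6.6 to the unit blocks $\neg L_1,\dots,\neg L_t$. An assignment falsifying a block makes some first $L_i$ true, and so extends the child $\sigma_i$.
- At a split point, apply Lemma 6.4 with $\mathcal A=\{\sigma\}$ and $X$ the set of frequent variables.
- At an end point that is itself an exit, nothing is needed.
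- At any other end point, apply Theorem 6.6 to the blocks of Lemma 7.3.

All triples used here are admissible. Indeed, the epoch never assigns a variable of $B$, and it assigns at most $th+m$ further variables.

Points of equal depth are leaves of one decision tree below $\sigma_0$, so their plans can run simultaneously. In the $j$th slot reserved for that depth, build this tree and execute the $j$th procedure of each point at its leaf. Treating the depths in decreasing order takes at most $hm(m+1)\le2^q$ slots. **Qed.**

## 8 The Simulation

We first show that a slot can refute its neighbour. Let $\theta$ and $V$ be as in Section 6.

**Lemma 8.1.** Let $\sigma\cup\{L\}$ be a slot, where $\sigma\supseteq\theta$ leaves $L$ unassigned and assigns at most $\ell$ variables of $V$. Its subtree can be completed in $2^{O(\ell^{26})}$ steps so that $\sigma$ becomes refuted.

**Proof:** Let $Z$ consist of the variable of $L$ and $\log g-1$ unassigned variables. Start an epoch at the position $(\sigma,\{0,1\}^Z)$. Recursively, start another one at each exit with a non-empty set of components.

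Consider a chain of nested epochs. By Lemma 7.3, each exit either keeps $I$ and lowers $\Phi$ by at least $1/4$, or leaves fewer than $|I|/2$ components. Since $-1\le\Phi\le\ell$, the first kind occurs at most $4\ell+4$ times in succession. The second kind occurs at most $\log g$ times.

By (1), a chain therefore has at most $g/2$ epochs. Each assigns at most $th+m$ variables, so the size assumption of Section 7.1 holds throughout.

Now split the given slot on its $\log g-1$ unassigned variables of $Z$. This gives $g/2$ slots. Use them for the nesting depths $g/2-1,\dots,0$, in this order.

The starting assignments $\sigma_0$ of the epochs of one depth are leaves of a decision tree below $\sigma$ that avoids $Z$. Build this tree in the slot for that depth. At each $\sigma_0$, split on its own set $Y$. The resulting $2^q$ nodes are $(\sigma_0,Z\cup Y)$-slots, and we run the plan of Theorem 7.4 in them.

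Its hypothesis holds: exits without components are refuted by saturation, and all other exits were refuted in the preceding slot. The last slot thus refutes $\sigma$.

Every path makes at most $Q+u$ decisions before it is closed or enters a batch. By Lemma 6.2, the number of steps is $O(2^{Q+u}S2^K)=2^{O(\ell^{26})}$. **Qed.**

**Theorem 8.2 (Simulation).** Every CNF with a resolution refutation of length $S$ has a regWRTI refutation of size $2^{O(\log^{28}S)}$.

**Proof:** Run the strategy of Theorem 5.2. Below each saturated node, build the tree of Lemma 5.4. This passes on $2^{O(c\ell^3)}=2^{O(\ell^{28})}$ nodes $\theta$ in total.

If $\theta$ has at most $n_0$ unassigned variables, finish it with the complete decision tree. Every leaf falsifies a clause of $F$.

Otherwise $\theta$ is narrow. By Proposition 2.1, there is a clause $H\in F|_\theta$ with at most $\ell$ literals. Build the complete decision tree on the variables of $H$, and order its children according to the reflected Gray code starting at $\neg H$. Its leaves $\gamma_1,\gamma_2,\dots$ are then visited so that consecutive ones differ in exactly one variable.

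We claim that each leaf is a slot when it is reached. The first leaf falsifies an input clause. If $\gamma_i$ is a slot and not the last leaf, apply Lemma 8.1 to the literal on which it differs from $\gamma_{i+1}$. This refutes $\theta\cup(\gamma_i\cap\gamma_{i+1})$, so $\gamma_{i+1}$ is a slot. The last leaf is closed directly.

In either case $\theta$ takes $2^{O(\ell^{26})}$ steps. The run is complete and has $2^{O(\ell^{28})}$ steps, and Theorem 4.1 gives the refutation. **Qed.**

**Corollary 8.3.** Resolution, regWRTI, regWRTL, and pool resolution simulate one another quasi-polynomially on all CNFs. In particular, no two of them are exponentially separated.

**Proof:** Combine Theorem 8.2 with the inclusions of Section 2.2. Conversely, resolution simulates all three systems by replacing clauses with subclauses [8]. **Qed.**

Buss, Hoffmann, and Johannsen proved that their non-greedy clause learning algorithm DLL-L-UP polynomially simulates regWRTI [8, Theorem 5.6]. With suitable decisions, this algorithm therefore simulates resolution quasi-polynomially without ever restarting.

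## 9 Related Work

NRCL [1] derives termination from the non-redundancy of its learned clauses with respect to an ordering induced by the trail. We use only subsumption, and apply it to a set of clauses that we can count. Regular runs of NRCL give priority to conflicts, whereas our runs postpone them.

Bonet, Buss, and Johannsen [7] refute guarded ordering and pebbling formulas in pool resolution. Their proofs open a branch whenever one of polynomially many clauses remains to be learned. Theorem 5.2 is a formula-independent version of that argument. Buss and Kołodziejczyk [9] treat the Stone formulas. These results give polynomial bounds without w-resolution for particular families, while ours covers every formula at quasi-polynomial cost.

Adding variables to the input goes back to Beame, Kautz, and Sabharwal [4]. Hertel et al. [17], Buss, Hoffmann, and Johannsen [8], and Beame and Sabharwal [5] use added variables to replace restarts. The idea of indexing many short searches by a counter comes from this line of work. Theorem 6.6 obtains such a counter from input variables that occur in the refutation being simulated.

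Buss and Yolcu [12] show that added variables even let regular resolution simulate resolution. In view of the exponential separation in [2], a simulation with added variables says little about the unchanged formula.

Buss and Thapen [10] free a variable by Davis–Putnam elimination in their study of DRAT without new variables, and Chi [13] maintains such an elimination throughout a proof. Lemma 6.5 is a related product construction. Repeated elimination alone cannot give our result, since its cost is doubly exponential in the number of variables. Sections 6 and 7 are designed to need only $O(\log\log S)$ eliminated variables at a time.

Buss and Thapen [11] propose formulas with a supercritical size–height trade-off as candidates for separating pool resolution from resolution. For pool resolution with degenerate inferences, Theorem 8.2 limits any such gap to a quasi-polynomial one.

Finally, exponential clause weights are familiar from Erdős and Selfridge [15], and branching on frequent variables from Fredman and Khachiyan [16]. Section 7 combines these devices with the counter of Theorem 6.6, which closes the one branch of a chain whose weight may grow.

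## 10 Conclusion

We proved that regWRTI and pool resolution simulate resolution on every CNF with quasi-polynomial overhead. For these models of clause learning, restarts cannot give an exponential advantage.

The result has three limits. The bound is not polynomial, and we did not optimize the exponent $28$. The proof uses w-resolution, so it does not cover the variants that allow only ordinary resolution inferences. It also relies on branching after a conflict, so it does not cover solvers that analyse every conflict immediately.

A natural next step is to determine the best exponent. Another is to decide whether slots can be built without w-resolution.
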